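\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\title[The anticanonical Iitaka inequality]{The anticanonical Iitaka inequality under numerical hypotheses}
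\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\rightarrow Y$ be an algebraic fibre space with general fibre $F$. We prove that $\kappa(X,-K_X)\leq\kappa(F,-K_F)+\kappa(Y,-K_Y)$ whenever $X$ is klt and $-K_X$ is nef, and more generally for all potentially klt pairs. No assumption is made on the anti-canonical linear systems. We also answer a question of Chang: it is not enough that the restricted base locus of $-K_X$ be vertical, although a modified inequality holds in that case.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\rightarrow Y$ be an algebraic fibre space between normal complex projective varieties, with general fibre $F$. Iitaka's inequality bounds the Kodaira dimension of $X$ from below by those of $F$ and $Y$. For anti-canonical divisors one looks for a bound in the opposite direction:
\begin{equation}\label{ineq}
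\kappa(X,-K_X)\leq\kappa(F,-K_F)+\kappa(Y,-K_Y).
\end{equation}
Chang \cite[Theorem 1.1]{Ch} proved this when $X$ is klt, $Y$ is $\bQ$-Gorenstein and the stable base locus of $-K_X$ does not dominate $Y$. That proof needs an effective divisor $B\sim_\bQ-K_X$ which is klt along $F$. Such a divisor need not exist, even when $X$ is smooth and $-K_X$ is nef.

We prove \eqref{ineq} under a purely numerical hypothesis. Following Choi and Park \cite{CP}, a projective pair $(X,\Delta)$ is \emph{potentially klt} if $L=-(K_X+\Delta)$ is pseudo-effective and
$$\inf_E\big(a(E;X,\Delta)-\sigma_E(L)\big)>0.$$
Here $E$ runs over the prime divisors over $X$, $a$ is the log discrepancy, and $\sigma_E$ is Nakayama's asymptotic order of vanishing, which is zero for nef divisors.

\begin{theorem}[cf. Theorem \ref{main}]\label{intromain}
Let $f:X\rightarrow Y$ be an algebraic fibre space between normal projective varieties, with general fibre $F$. Let $(X,\Delta)$ be a potentially klt pair, for instance a klt pair with $-(K_X+\Delta)$ nef. Then
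$$\kappa(X,-(K_X+\Delta))\leq\kappa(F,-(K_F+\Delta_F))+\kappa(Y,-K_Y).$$
\end{theorem}

The full statement, Theorem \ref{main}, also contains Chang's theorem, and does not require $Y$ to be $\bQ$-Gorenstein.

\begin{example}
Let $S$ be the blow-up of $\bP^2$ at nine very general points, $C\subset S$ its anti-canonical curve, and $Y$ a Fano manifold. On $X=S\times Y$ the divisor $-K_X$ is nef, and equality holds in \eqref{ineq} for the projection to $Y$. Every effective $B\sim_\bQ-K_X$ contains $C\times Y$ with coefficient one, so none is klt along $F$.
\end{example}

Our starting point was the following question \cite[Question 5.2]{Ch}, stated here without boundary or twist.

\begin{question}\label{q}
Let $X$ be klt with $-K_X$ $\bQ$-effective. Does \eqref{ineq} hold as soon as the restricted base locus $\mathbf B_-(-K_X)$ does not surject onto $Y$?
\end{question}

By Theorem \ref{intromain} the answer is yes when $\mathbf B_-(-K_X)$ is empty. In general it is no. Example \ref{ex2} is a smooth $\bP^1$-bundle satisfying the hypothesis, for which the three terms of \eqref{ineq} are $2$, $1$ and $0$. The same example shows that Theorem \ref{intromain} fails for log canonical pairs with $-(K_X+\Delta)$ nef, even if $\Delta$ is vertical.

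What remains true under the hypothesis of Question \ref{q} is expressed by the invariant
$$\kappa^+(Y,H)=\sup\{\kappa(Y,G)\mid G\text{ a $\bQ$-divisor},\ H-G\text{ pseudo-effective}\}.$$
Theorem \ref{intromain} is deduced from the next two results.

\begin{theorem}[cf. Theorem \ref{plus}]\label{introplus}
Let $f$ be as above and let $(X,\Delta)$ be a pair with $(F,\Delta_F)$ klt. Let $D$ be a $\bQ$-Cartier divisor on $Y$ and put $L=-(K_X+\Delta)-f^*D$. If $\mathbf B_-(L)$ does not surject onto $Y$, then
$$\kappa(X,L)\leq\kappa(F,L|_F)+\kappa^+(Y,-K_Y-D).$$
\end{theorem}

\begin{theorem}[cf. Theorem \ref{cp}]\label{introcp}
If $(Y,D)$ is potentially klt, then
$$\kappa^+(Y,-K_Y-D)=\kappa(Y,-K_Y-D).$$
\end{theorem}

Theorem \ref{introcp} is the anti-canonical counterpart of a conjecture of Campana and Peternell on $K_Y$ \cite{CaP}. The closest earlier results are the following.
\begin{itemize}
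\item Ejiri and Gongyo \cite{EG} proved $\kappa(X,L)\leq\kappa(F,L|_F)$ for klt pairs with $L=-(K_{X/Y}+\Delta)$ nef. This gives the nef case of Theorem \ref{intromain} when $K_Y\sim_\bQ0$.
\item Benozzo, Brivio and Chang \cite[Theorem 3.1]{BBC} weakened Chang's hypothesis to the existence of one effective $B\sim_\bQ L$ with $(X,\Delta+B)$ klt along $F$. They also obtained a version in positive characteristic.
\item Theorem \ref{intromain} forces nonvanishing for nef anti-canonical divisors (Example \ref{ex1}), so its proof has to pass through such a statement. Nonvanishing was proved for threefolds in \cite{LMPTX,Mu}, and under hypotheses on the metric in \cite{O3,O4}.
\end{itemize}

The proofs of Theorems \ref{intromain} and \ref{introcp} use one deep result from a recent preprint, the local phase theorem of \cite{O1}. It is stated as Theorem \ref{phase}. Theorem \ref{introplus} and the counterexamples do not depend on it.

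The paper is organized as follows. Section 2 fixes notation and states the results we quote. In Section 3 we bound the subsheaves of $f_*\cO_X(mL)$ by Viehweg's fibre product method and deduce Theorem \ref{introplus}. Section 4 shows that being potentially klt descends to the base of a fibre space. Section 5 supplies the nonvanishing, and Section 6 completes the proofs of Theorems \ref{intromain} and \ref{introcp}. Section 7 contains the counterexamples.

\section{Preliminaries}

We work over $\bC$, and divisors have rational coefficients. An \emph{algebraic fibre space} is a projective surjective morphism of normal varieties with connected fibres. In a \emph{pair} $(X,\Delta)$, the divisor $\Delta$ is effective and $K_X+\Delta$ is $\bQ$-Cartier. We extend log discrepancies homogeneously to divisorial valuations $v=c\cdot\ord_E$, $c>0$. A pair is \emph{$\eps$-lc} if $a(E;X,\Delta)\geq\eps$ for all $E$. The notation $D_i\to L$ means convergence of numerical classes. We use \cite{KM} and \cite{BCHM} freely.

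\subsection{Pseudo-effective divisors}

A Weil divisor $G$ on a normal projective variety is \emph{pseudo-effective} if $G+A$ is $\bQ$-effective for every ample $A$. We write $G\preceq H$ if $cH-G$ is pseudo-effective for some rational $c>0$. Thus
$$\kappa^+(Y,H)=\sup_{G\preceq H}\kappa(Y,G)\geq\kappa(Y,H).$$
Both $\kappa$ and $\kappa^+$ are unchanged by a small $\bQ$-factorialization.

For $N$ pseudo-effective and $\bQ$-Cartier, $\sigma_v(N)$ is the limit, as the ample divisor $A$ tends to zero, of $\inf\{v(B)\mid0\leq B\sim_\bQ N+A\}$. It is a convex, homogeneous, lower semicontinuous function of the numerical class, and is invariant under birational pullback. If $q$ is birational and $\Xi\geq0$ is $q$-exceptional, then
\begin{equation}\label{exc}
\sigma_v(q^*N+\Xi)=\sigma_v(N)+v(\Xi).
\end{equation}
See \cite[Chapter III]{N}. In particular, a pseudo-effective exceptional divisor $\Xi=\Xi^+-\Xi^-$ on a smooth variety is effective. Indeed, \eqref{exc} and convexity show that Nakayama's negative part of $\Xi$ contains $\Xi^+$, so that $-\Xi^-$ is pseudo-effective.

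For a big divisor $N$ on a smooth projective variety $W$, the asymptotic multiplier ideal satisfies
\begin{equation}\label{mult}
v(\cJ(\|N\|))\leq\sigma_v(N)\leq v(\cJ(\|N\|))+a(v;W).
\end{equation}
The first inequality is subadditivity and the second follows from the definition \cite[Chapter 11]{La}. By \eqref{mult} and uniform global generation \cite[Corollary 11.2.13]{La}, there is an ample Cartier divisor $A$ on $W$ such that
\begin{equation}\label{unif}
\ord_E|N+A|\leq\sigma_E(N)
\end{equation}
for every pseudo-effective Cartier divisor $N$ and every $E$ over $W$.

\subsection{Positivity of relative canonical divisors}

\begin{lemma}\label{wp}
Let $Y$ be a normal projective variety and $U\subset Y$ a smooth open subset whose complement has codimension at least two. Let $h:V\rightarrow U$ be an equidimensional algebraic fibre space, and $(V,\Theta)$ a pair which is klt over the generic point of $U$.
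\begin{enumerate}
\item If $K_V+\Theta$ is $h$-ample, then $K_{V/U}+\Theta+h^*A$ is $\bQ$-effective for every ample divisor $A$ on $Y$.
\item If $K_{V/U}+\Theta\sim_\bQ h^*G$, then $G$ is $\bQ$-effective.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a resolution $Y'\rightarrow Y$ which is an isomorphism over $U$, and a smooth projective $V'$ with a morphism $h':V'\rightarrow Y'$ such that $V'$ is a log resolution of $(V,\Theta)$ over $U$. Let $\Theta'$ be the closure of the positive horizontal part of the crepant pullback of $\Theta$. We may assume that $(V',\Theta')$ is klt.

In (1), the sheaf $h'_*\cO(k(K_{V'/Y'}+\Theta'))$ is nonzero for large divisible $k$. It is weakly positive by \cite[Theorem 4.13]{C} or \cite[Theorem 1.1]{Fu}. Over $U$ it is contained in $h_*\cO(k(K_{V/U}+\Theta))$. Multiplying sections gives the assertion outside the preimage of a subset of codimension two in $U$. This suffices because $h$ is equidimensional.

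In (2), the canonical bundle formula gives $G\sim_\bQ B_U+M_U$. The discriminant $B_U$ is effective because $\Theta$ is. The moduli b-divisor is b-nef and abundant on projective models of $U$ by \cite[Theorem 3.3]{A}, so $M_U$ is $\bQ$-effective.
\end{proof}

We also use generalized pairs $(X,B+\mathbf M)$ in the sense of \cite{BZ}, with $\mathbf M$ given by a nef $\bQ$-divisor on a higher model. We call one a \emph{klt Calabi--Yau structure} on $X$ if it is generalized klt and $K_X+B+\mathbf M_X\sim_\bQ0$. We need three facts about them.
\begin{itemize}
\item Such a structure pushes forward under a birational contraction, with the same generalized log discrepancies.
\item Any finite set of exceptional divisors with generalized log discrepancy at most one is the set of exceptional divisors of a $\bQ$-factorial projective model $X'\rightarrow X$ \cite[Lemma 4.5]{BZ}. The empty set gives a small $\bQ$-factorialization.
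\item If $X$ has such a structure, so does the base of any algebraic fibre space $X\rightarrow Y$, by the generalized canonical bundle formula \cite[Theorem 1.4]{Fi}.
\end{itemize}

\subsection{Boundedness}

By \cite[Theorem 1.1]{B}, the $\eps$-lc Fano varieties of a given dimension form a bounded family. The next statement follows from \cite[Theorem 1.8]{B} by halving the log canonical threshold given there.

\begin{theorem}[Birkar]\label{birkar}
Let $(X,\Delta)$ be a $\bQ$-factorial projective klt pair, $\eps>0$, and $\Omega\subset N^1(X)_\bR$ a bounded set. There is a rational number $0<c<1$ with the following property. If $B,B'\geq0$ have classes in $\Omega$ and $(X,\Delta+B)$ is $\eps$-lc, then $(X,\Delta+B+cB')$ is $\eps/2$-lc.
\end{theorem}

In particular $c\cdot\ord_EB'\leq a(E;X,\Delta+B)$ for all $E$.

The following is the ``local phase assertion'' of \cite[Section 3]{O1}. The \emph{angle} of $e^{2\pi\sqrt{-1}\alpha}$ is $\alpha\in\bR/\bZ$.

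\begin{theorem}[\cite{O1}]\label{phase}
Let $(V_i,o_i)$ be a sequence of algebraic Gorenstein klt germs of fixed dimension $n\geq2$, with $o_i$ closed. Suppose that a finite cyclic group $\mathsf G_i$ acts on an affine representative of the germ, fixes $o_i$, and admits a semi-invariant generator of the canonical sheaf near $o_i$. Let $\gamma_i\in\mathsf G_i$.

After passing to a subsequence, there are a constant $C$, a positive integer $\ell$, and divisorial valuations $w_i$ centred at $o_i$, such that $a(w_i;V_i)\leq C$ and
$$w_i(z)\equiv\ell\cdot\operatorname{angle}\chi(\gamma_i)\pmod\bZ$$
for every nonzero semi-invariant rational function $z$ of character $\chi$.
\end{theorem}

\section{Direct images and the anti-canonical divisor of the base}

In this section $f:X\rightarrow Y$ is an algebraic fibre space between normal projective varieties with general fibre $F$ of dimension $d$. We fix a pair $(X,\Delta)$ and a $\bQ$-Cartier divisor $D$ on $Y$, and put
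$$L=-(K_X+\Delta)-f^*D,\qquad H=-K_Y-D.$$
We consider two conditions.
\begin{itemize}
\item[(N)] There is a rational $\eps>0$ such that, for every ample $A$, some effective $B\sim_\bQ L+A$ makes $(X,\Delta+(1+\eps)B)$ klt over the generic point of $Y$.
\item[(E)] Some effective $B\sim_\bQ L$ makes $(X,\Delta+B)$ klt over the generic point of $Y$.
\end{itemize}
Condition (E) is the hypothesis of \cite[Theorem 3.1]{BBC}, and it implies (N). Suppose that $(F,\Delta_F)$ is klt. By Bertini's theorem, (E) holds if the stable base locus $\mathbf B(L)$ does not dominate $Y$. Likewise (N) holds if $\mathbf B_-(L)=\bigcup_A\mathbf B(L+A)$ does not surject onto $Y$.

\begin{proposition}\label{det}
Assume {\rm(N)} and fix an ample divisor $A$ on $X$. There are a rational $c>0$ and a divisor $A'$ on $Y$ with the following property. Let $0\leq t\leq1$ be rational, let $m>0$ be an integer with $m(L+tA)$ Cartier, and let $\cV\subset f_*\cO_X(m(L+tA))$ be a coherent subsheaf of rank $r>0$. Then
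$$cH+tA'-\frac{c_1(\cV)}{mr}$$
is pseudo-effective. If {\rm(E)} holds, $c$ can be chosen so that this divisor is $\bQ$-effective when $t=0$.
\end{proposition}
\begin{proof}
For a divisor $N$, write $N^{(r)}$ for the sum of its pullbacks to an $r$-fold product or fibre product. Let $(F_0,\Delta_0)$ be the geometric generic fibre, a klt pair. There is a rational $\alpha>0$, independent of $r$, such that $(F_0^r,\Delta_0^{(r)}+\alpha\Gamma)$ is klt for every effective $\Gamma\sim_\bQ(L+A)^{(r)}$. For smooth $F_0$ and $\Delta_0=0$ this is \cite[Corollaries 5.11 and 5.21]{V}. In general, apply that case on a log resolution of $(F_0,\Delta_0)$, and take a convex combination with a slightly enlarged klt boundary. As $A$ is ample, the same $\alpha$ works for $L+tA$. Put
$$\lambda=\min\{1/2,\ \eps\alpha/(1+\eps)\},\qquad c=1/\lambda,\qquad A'=f_*(A^{d+1})/(A^d\cdot F).$$

Choose a smooth open $U\subset Y$, with complement of codimension at least two, over which $f$ is flat and $\cV$ is locally free. The $r$-fold fibre product of $f^{-1}(U)$ over $U$ is flat with integral generic fibre, so it is integral. Let $V$ be its normalization, with projections $p_j:V\rightarrow X$ and $h:V\rightarrow U$. We have
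$$K_{V/U}+\Theta_0\sim_\bQ(K_X+\Delta)^{(r)}-rh^*K_U,$$
where $\Theta_0\geq0$ restricts to $\Delta_0^{(r)}$ on $F_0^r$. Indeed, outside codimension two we may replace $X$ by its smooth locus. The fibre product is then a local complete intersection, and its relative dualizing sheaf is the product of those of the factors. Normalization adds to $\Delta^{(r)}$ the conductor, which is effective and vertical.

The inclusion $\det\cV\subset\cV^{\otimes r}$ defines an effective Cartier divisor
$$\Gamma\sim m(L+tA)^{(r)}-h^*c_1(\cV)$$
on $V$. For rational $\delta>0$ take $B\sim_\bQ L+\delta A$ as in (N), and set
$$\Theta=\Theta_0+(1-\lambda)B^{(r)}+\frac\lambda m\Gamma.$$
On $F_0^r$ both $\Delta_0^{(r)}+(1+\eps)B^{(r)}$ and $\Delta_0^{(r)}+\frac\alpha m\Gamma$ are klt boundaries. By convexity, $(V,\Theta)$ is klt over the generic point of $U$. Moreover
$$K_{V/U}+\Theta\sim_\bQ sA^{(r)}+rh^*G,\qquad s=(1-\lambda)\delta+\lambda t,\quad G=H-\frac{\lambda c_1(\cV)}{mr}.$$
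By Lemma \ref{wp}(1), $sA^{(r)}+rh^*(G+A_Y)$ is $\bQ$-effective for every ample $A_Y$ on $Y$. Intersect it with $\prod_j(p_j^*A)^d$, a product of semiample divisors, and push forward to $U$. By the projection formula the result is
$$r(A^d\cdot F)^r\,(sA'+G+A_Y).$$
So $sA'+G+A_Y$ is $\bQ$-effective on $U$, and hence on $Y$. Letting $\delta$ tend to zero shows that $G+\lambda tA'$ is pseudo-effective, which is the first assertion.

Under (E), take $B\sim_\bQ L$ and $\eps$ so small that $(X,\Delta+(1+\eps)B)$ is klt over the generic point of $Y$. For $t=0$ the same construction gives $K_{V/U}+\Theta\sim_\bQ rh^*G$, and Lemma \ref{wp}(2) applies.
\end{proof}

\begin{theorem}\label{plus}
If {\rm(N)} holds, then $\kappa(X,L)\leq\kappa(F,L|_F)+\kappa^+(Y,H)$. If {\rm(E)} holds, then $\kappa(X,L)\leq\kappa(F,L|_F)+\kappa(Y,H)$.
\end{theorem}
\begin{proof}
We may assume $\kappa(X,L)\geq0$. Choose $m_0$ such that $m_0L$ is Cartier and defines a rational map $\phi:X\dashrightarrow\bP^N$ whose image has dimension $\kappa(X,L)$. For general $y\in Y$, let $Z_y$ be the closure of the image of the fibre $F_y$, and let $j$ be its degree. Then $Z_y$ is the common zero set of the forms of degree $j$ which vanish on it.

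Put $m=jm_0$, and let $\cV\subset f_*\cO_X(mL)$ be the subsheaf generated by global sections. It defines a rational map $\gamma$ from $Y$ to a Grassmannian, sending a general point $y$ to the kernel of
$$H^0(X,mL)\rightarrow H^0(F_y,mL|_{F_y}).$$
By the choice of $j$, the point $\gamma(y)$ determines $Z_y$. The Pl\"ucker coordinates of $\gamma$ are sections of $\cO_Y(c_1(\cV))$. Since the $Z_y$ sweep out a dense subset of $\phi(X)$, we get
$$\kappa(X,L)\leq\dim Z_y+\dim\gamma(Y)\leq\kappa(F,L|_F)+\kappa(Y,c_1(\cV)).$$
Now apply Proposition \ref{det} with $t=0$. Under (N) it gives $c_1(\cV)\preceq H$. Under (E) it gives $\kappa(Y,c_1(\cV))\leq\kappa(Y,H)$.
\end{proof}

\section{Potentially klt pairs and their images}

We call a variety $X$ potentially klt if the pair $(X,0)$ is. A potentially klt pair is klt, and its small $\bQ$-factorializations are potentially klt. We first turn the definition into a statement about effective divisors.

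\begin{lemma}\label{approx}
Let $(X,\Delta)$ be a $\bQ$-factorial projective klt pair, $L$ any divisor on $X$, and $\pi:W\rightarrow X$ a resolution. Let $G\geq0$ be a divisor on $W$ with $\pi^*L-G$ pseudo-effective, and put
$$\psi(E)=\sigma_E(\pi^*L-G)+\ord_EG.$$
Suppose that $a(E;X,\Delta)-\psi(E)\geq\eps$ for all $E$, where $0<\eps\leq1/2$. Then there are effective divisors $B_m\to L$ such that $(X,\Delta+B_m)$ is $\eps/2$-lc and $\liminf_m\ord_EB_m\geq\psi(E)$ for each $E$.
\end{lemma}
\begin{proof}
Take $A$ as in \eqref{unif} and, for large divisible $m$, a general member $\Gamma_m$ of $|m(\pi^*L-G)+A|$. By \eqref{unif} and Bertini's theorem on a log resolution of this linear system,
$$a(E;X,\Delta)-\ord_E(\tfrac1m\Gamma_m+G)\geq\eps\quad\text{for all }E.$$
Put $B_m'=\pi_*(\frac1m\Gamma_m+G)$ and $\Xi=\pi^*\pi_*A-A\geq0$. Then $\pi^*B_m'=\frac1m\Gamma_m+G+\frac1m\Xi$. Since $(X,\Delta)$ is klt, there is an integer $b>0$ with $\ord_E\Xi\leq b\cdot a(E;X,\Delta)$ for all $E$. For $B_m=\frac m{m+b}B'_m$ we obtain
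$$a(E;X,\Delta+B_m)\geq\frac m{m+b}\,\eps.$$
Clearly $B_m\to L$. The last assertion follows from the lower semicontinuity of $\sigma_E$.
\end{proof}

\begin{definition}
A \emph{Calabi--Yau sequence} for a $\bQ$-factorial projective pair $(X,\Delta)$ is a sequence of effective divisors $B_i\to-(K_X+\Delta)$ such that the pairs $(X,\Delta+B_i)$ are $\eps$-lc for a fixed $\eps>0$.
\end{definition}

By Lemma \ref{approx} with $G=0$, and by lower semicontinuity, such a sequence exists if and only if $(X,\Delta)$ is potentially klt. In that case $X$ is potentially klt too. By Theorem \ref{birkar}, the pairs $(X,\Delta+(1+c)B_i)$ are klt for a fixed $c>0$. Given an ample $A$, the divisor $L+A-B_i$ is ample for large $i$, where $L=-(K_X+\Delta)$. Adding a general member of its $\bQ$-linear system to $B_i$, we find
\begin{equation}\label{globalN}
0\leq B\sim_\bQ L+A\quad\text{with }(X,\Delta+(1+c)B)\text{ klt}.
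\end{equation}
In particular (N) holds, with $D=0$, for every algebraic fibre space $X\rightarrow Y$.

Next we need a model on which $L$ becomes nef. For the anti-canonical minimal model program see \cite{CJL,KL}. The proof below adapts the argument given for $K_X$ in \cite[Section 3]{O1}. The uniform estimate and the countability argument are taken from there.

\begin{proposition}\label{model}
Let $(X,\Delta)$ be $\bQ$-factorial and potentially klt, and $L=-(K_X+\Delta)$. There is a birational contraction to a $\bQ$-factorial projective klt pair $(X',\Delta')$ such that $L'=-(K_{X'}+\Delta')$ is nef and, on a common resolution with projections $p$ and $q$, the divisor $p^*L-q^*L'$ is effective and $q$-exceptional.
\end{proposition}
\begin{proof}
We may assume $n=\dim X\geq2$. Fix an ample $A$ and positive rational numbers $t_i\to0$. By \eqref{globalN}, $L+t_iA$ is a positive multiple of a big klt log canonical divisor. So it has a $\bQ$-factorial minimal model $X_i$ by \cite{BCHM}. Denote pushforwards to $X_i$ by the index $i$. On a common resolution, both $p^*(L+t_iA)-q^*(L_i+t_iA_i)$ and $q^*A_i-p^*A$ are effective and $q$-exceptional. Hence so is $p^*L-q^*L_i$. Put $e_i(v)=v(p^*L-q^*L_i)$. Using \eqref{exc} we get
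\begin{gather*}
\sigma_v(L+t_iA)\leq e_i(v),\qquad \sigma_v(L)=e_i(v)+\sigma_v(L_i),\\
a(v;X_i,\Delta_i)=a(v;X,\Delta)-e_i(v)\geq a(v;X,\Delta)-\sigma_v(L).
\end{gather*}
Thus $(X_i,\Delta_i)$ is klt. We show that $L_i$ is nef for large $i$.

\emph{Step 1. Uniform estimates.} Fix a resolution $\pi:W\rightarrow X$ and an effective $B'$ on $X$ with $a(v;W)\leq a(v;X,\Delta)+v(B')$ for all $v$. If $(B_j)$ is a Calabi--Yau sequence, the right side is $a(v;X,\Delta+B_j)+v(B_j+B')$. By Theorem \ref{birkar} this is at most $C_0\,a(v;X,\Delta+B_j)$ for a constant $C_0$. Letting $j\to\infty$ gives
\begin{equation}\label{compare}
a(v;W)\leq C_0\,a(v;X_i,\Delta_i)\quad\text{for all $v$ and $i$}.
\end{equation}
Fix a positive integer $s$. The ideals $\cJ(\|s\pi^*(L+tA)\|)$ decrease as $t\in(0,1]$ decreases. By Nadel vanishing, their twists by one fixed line bundle are all globally generated. So they equal a fixed ideal $\cJ_s$ for small $t$. By \eqref{mult}, for $i\geq i(s)$ and all $v$,
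\begin{equation}\label{squeeze}
\frac{v(\cJ_s)}s\leq e_i(v)\leq\sigma_v(L)\leq\frac{v(\cJ_s)+a(v;W)}s.
\end{equation}

\emph{Step 2. There is a countable set $\Sigma\subset\bR$ with the following property. If $v_i$ are integer-valued divisorial valuations, given for infinitely many $i$, and $a(v_i;W)$ is bounded, then a subsequence of $e_i(v_i)$ converges to an element of $\Sigma$.}

Choose a countable algebraically closed field $k_0\subset\bC$ and a model $W_0$ of $W$ over $k_0$ on which all the $\cJ_s$ are defined. Suppose $a(v_i;W)\leq C$. For each $z\in k_0(W_0)^*$ the integers $v_i(z)$ are bounded, because the zeros and poles of $z$ have positive log canonical thresholds. So a subsequence converges pointwise to an integer-valued valuation $v_\infty$ of $k_0(W_0)$.

Let $\mathfrak a\neq0$ be an ideal sheaf on a smooth projective model $W_1\rightarrow W_0$. Then $v_i(\mathfrak a)=v_\infty(\mathfrak a)$ for large $i$. To see this, take an affine chart containing the centre of $v_\infty$, and evaluate on finitely many generators of its coordinate ring and of $\mathfrak a$. In particular $v_\infty(K_{W_1/W_0})\leq C$. Blowing up a centre of codimension at least two, and resolving, raises this number by at least one. Hence $v_\infty$ is trivial or divisorial, and there are only countably many possibilities for it. By \eqref{squeeze}, $e_i(v_i)$ converges to $\lim_sv_\infty(\cJ_s)/s$, which depends only on $v_\infty$.

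\emph{Step 3. The Cartier indices of the $L_i$ are bounded.} Fix $r_0$ with $r_0L$ Cartier. Suppose that, along a subsequence, $r_0L_i$ has local index $r_i\to\infty$ at a closed point $x_i\in X_i$. Let $\Lambda_i$ be the finite subgroup of the local class group at $x_i$ generated by $K_{X_i}$ and $r_0L_i$. Write it as a direct sum of cyclic groups, and let $V_i$ be the normalized fibre product of the corresponding index one covers.

This cover is \'etale in codimension one, is Galois with group $\operatorname{Hom}(\Lambda_i,\bC^*)$, and has a single point $o_i$ over $x_i$. A divisor with class in $\Lambda_i$ pulls back to the divisor of a semi-invariant function whose character is that class. Hence $V_i$ is klt and Gorenstein with a semi-invariant canonical generator, and $r_0L_i$ pulls back to $\operatorname{div}z_i$, where $z_i$ has a character $\chi_i$ of order $r_i$.

Let $\alpha\in\bR/\bZ$. Choose $\gamma_i$ in the Galois group with $\operatorname{angle}\chi_i(\gamma_i)\to\alpha$, and apply Theorem \ref{phase} to the groups $\langle\gamma_i\rangle$. The restriction $v_i$ of $w_i$ to $\bC(X)$ is integer-valued and divisorial. We have $a(v_i;X_i,\Delta_i)\leq a(v_i;X_i)=a(w_i;V_i)$, so $a(v_i;W)$ is bounded by \eqref{compare}. Moreover
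$$r_0e_i(v_i)=v_i(r_0L)-w_i(z_i)\longrightarrow-\ell\alpha\quad\text{in }\bR/\bZ.$$
By Step 2, $-\ell\alpha$ lies in the image of $r_0\Sigma$ for some positive integer $\ell$. This leaves only countably many $\alpha$, a contradiction.

\emph{Step 4. Nefness.} Choose $I$ with $IL_i$ Cartier for all $i$, and put $b=2nI+2$. By \eqref{compare} and \eqref{squeeze}, for large $i$ we have
$$b\,\sigma_v(L_i)\leq\tfrac12a(v;X_i,\Delta_i)\quad\text{for all }v.$$
Fix such an $i$. Lemma \ref{approx} gives klt pairs $(X_i,\Delta_i+B_m)$ with $K_{X_i}+\Delta_i+B_m\to(b-1)L_i$. If $L_i$ is not nef, fix an $L_i$-negative extremal ray. For large $m$ the cone theorem gives a curve $C_m$ in this ray with $-(K_{X_i}+\Delta_i+B_m)\cdot C_m\leq2n$. The classes of the $C_m$ are proportional and $-L_i\cdot C_m\geq1/I$. Letting $m\to\infty$ gives $(b-1)/I\leq2n$, a contradiction.
\end{proof}

\begin{corollary}\label{image}
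A $\bQ$-factorial projective variety $X$ is potentially klt if and only if it has a klt Calabi--Yau structure. In this case:
\begin{enumerate}
\item there is $\eps>0$ such that every $\bQ$-factorial projective birational contraction of $X$ is potentially klt and $\eps$-lc;
\item the base of any algebraic fibre space $X\rightarrow Y$ has a potentially klt small $\bQ$-factorialization.
\end{enumerate}
\end{corollary}
\begin{proof}
If $X$ is potentially klt, apply Proposition \ref{model} with $\Delta=0$. Take $q^*L'$ as nef part and $p_*(p^*L-q^*L')$ as boundary. The generalized log discrepancies are the log discrepancies of $X'$.

Conversely, a klt Calabi--Yau structure gives $\pi^*(-K_X)\sim_\bQ M+G$ on a resolution, with $M$ nef and $G\geq0$. Its generalized log discrepancies $a(E;X)-\ord_EG$ have a positive lower bound, and $\sigma_E(-K_X)\leq\ord_EG$. So $X$ is potentially klt. Statements (1) and (2) now follow from the facts listed in Section 2.2.
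\end{proof}

\section{Effectivity below the anti-canonical divisor}

\subsection{Metrics with minimal singularities}

Weights are normalized so that $\log|s|^2$ has generic Lelong number $\nu_E=\ord_Es$ along $E$. The next proposition is the anti-canonical version of a theorem of \cite{O2} on nef klt adjoint divisors. The method of proof, by extremal sections, is due to that paper; see also \cite[Section 3]{CaoP}.

\begin{proposition}\label{lelong}
Let $X$ be a projective klt variety with $L=-K_X$ nef. Let $\pi:W\rightarrow X$ be a log resolution and $\varphi$ a plurisubharmonic (psh) weight with minimal singularities on $\pi^*L$. Suppose that for some $c>0$ we have $\nu_E(\varphi)\leq(1-c)a(E;X)$ for all $E$. Then all Lelong numbers of $\varphi$ vanish.
\end{proposition}
\begin{proof}
Write $K_W+\Theta=\pi^*K_X$, and let $\phi_\Theta$ be the singular weight defined by $\Theta$. Fix $0<\eta<1$ with $(1+\eta)(1-c)<1$. By the valuative criterion of integrability \cite[Appendix B]{BBJ}, $e^{-(1+\eta)\varphi-\phi_\Theta}$ is locally integrable. In particular $\mu=e^{-\varphi-\phi_\Theta}$ is a finite measure on $W$.

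Choose an ample Cartier divisor $A$ on $X$ such that $mL+A$ is free for all $m>0$ with $mL$ Cartier. Let $\phi_A$ be a smooth psh weight on $\pi^*A$, and put $\varphi_m=\varphi+\frac1m\phi_A$. For $s\in H^0(X,mL+A)$ define
$$\rho_s=\tfrac1m\log|s|^2-\varphi_m,\qquad J(s)=\int_We^{\eta\rho_s}\,d\mu.$$
The function $J$ is continuous, homogeneous of positive degree, and positive for $s\neq0$.

Suppose that $\varphi$ has positive Lelong number at $x\in W$. Minimize $J$ among the sections with a fixed nonzero value at $x$, and rescale. This gives $s_m$ with $s_m(x)\neq0$ and
\begin{equation}\label{extremal}
J(s_m)=1,\qquad J(s')\geq1\ \text{ whenever }s'(x)=s_m(x).
\end{equation}
Put $\rho_m=\rho_{s_m}$, and let $\mu_m=e^{\eta\rho_m}\mu$, a probability measure.

\emph{Step 1. For some $t\geq0$, $\mu_m\{\rho_m\geq t\}\to0$ along a subsequence.} Write $\varphi=\phi_L+g$ with $\phi_L$ a smooth weight, and $\rho_m=g_m-g$. The $g_m$ are quasi-psh with a uniform lower bound on their complex Hessians. Along a subsequence, $g_m-\sup g_m$ converges in $L^1$ and almost everywhere. The measure $e^{-\eta g}\mu$ is finite and $\int e^{\eta g_m}e^{-\eta g}d\mu=1$. By dominated convergence, $\sup g_m$ therefore has a finite limit. So the $g_m$ are uniformly bounded above and converge almost everywhere to some $g_\infty$ with $\phi_L+g_\infty$ psh. By minimality, $g_\infty\leq g+t-1$ for some $t\geq0$. Dominated convergence proves the claim.

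\emph{Step 2. A competing section.} Let $k\geq1$ be an integer so large that $e^{-k\varphi}$ is not $\mu$-integrable near $x$. For $m>k+1$ write $s=s_m$, $\rho=\rho_m$ and $u=\frac1m\log|s|^2$. Consider the psh weight
$$\Phi=(m-k-1)u+k\varphi_m+\log(e^u+e^{\varphi_m})$$
on $\pi^*(mL+A)$. It satisfies $|s|^2e^{-\Phi}=e^{(k+1)\rho}/(1+e^\rho)$. Fix a smooth $\chi:\bR\rightarrow[0,1]$ which is $0$ on $(-\infty,t]$ and $1$ on $[t+1,\infty)$. We claim that there is $s'\in H^0(X,mL+A)$ with
\begin{equation}\label{ltwo}
\int_W|s'-\chi(\rho)s|^2e^{-\Phi}\,d\mu\leq C_1\,\mu\{t\leq\rho\leq t+1\},
\end{equation}
where $C_1$ does not depend on $m$.

Work on an affine open set which avoids $\Theta$ and the zeros of $s$, and on which the bundles are trivial. Exhaust it by relatively compact Stein open sets. On each of them, replace $\varphi$ by smooth psh functions decreasing to it. For the resulting smooth data,
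$$\sqrt{-1}\,\partial\bar\partial\Phi\geq\frac{e^\rho}{(1+e^\rho)^2}\,\sqrt{-1}\,\partial\rho\wedge\bar\partial\rho.$$
Apply the $L^2$ estimate \cite[Th\'eor\`eme 4.1]{D} to forms of top holomorphic degree, with weight $\Phi+\varphi+\phi_\Theta$. It solves $\bar\partial w=\bar\partial(\chi(\rho)s)$ with squared norm at most
$$\int\chi'(\rho)^2(1+e^\rho)e^{k\rho}\,d\mu.$$
Passing to weak limits gives a holomorphic $s'=\chi(\rho)s-w$ on the affine open set which satisfies \eqref{ltwo}. The $L^2$ bound shows that $s'$ extends to $W$ with poles at most along $\lceil-\Theta\rceil$. This divisor is $\pi$-exceptional, so $s'\in H^0(X,mL+A)$ as claimed.

Near $x$ we have $\chi(\rho)=1$ and $\Phi=k\varphi+O(1)$. By the choice of $k$, \eqref{ltwo} forces $s'(x)=s(x)$.

\emph{Step 3. The contradiction.} Put $b=k+1-\eta$ and $\theta=\min\{1,e^{b\rho}\}$. Then $\theta e^{\eta\rho}\leq2|s|^2e^{-\Phi}$. Since $t\geq0$, \eqref{ltwo} gives
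$$I_m:=\int|s'/s|^2\,\theta\,d\mu_m\leq(2+4C_1)\,\mu_m\{\rho\geq t\}.$$
Also $\int\theta^{-\eta/b}d\mu_m\leq1+\mu(W)$. Let $q=\eta/m$, and take $m$ so large that $q/(1-q)\leq\eta/b$. By \eqref{extremal} and the inequalities of H\"older and Jensen,
\begin{align*}
1\leq J(s')^{1/q}&=\Big(\int|s'/s|^{2q}d\mu_m\Big)^{1/q}\\
&\leq I_m\Big(\int\theta^{-q/(1-q)}d\mu_m\Big)^{(1-q)/q}\leq I_m\,(1+\mu(W))^{b/\eta}.
\end{align*}
This contradicts Step 1.
\end{proof}

\subsection{Rationally connected varieties}

The next proof uses Mori fibre spaces to lower the dimension, in the manner of \cite{DHP,G}. Its last step, which passes from differential forms to divisors, follows \cite{LP,LMPTX}.

\begin{theorem}\label{face}
Let $X$ be a $\bQ$-factorial, rationally connected, potentially klt variety. Every pseudo-effective divisor $R\preceq-K_X$ is $\bQ$-effective.
\end{theorem}
\begin{proof}
We use induction on $n=\dim X$. Numerical and $\bQ$-linear equivalence agree on $X$. Put $L=-K_X$ and fix a Calabi--Yau sequence $(B_i)$. Let $N_0(X)\subset N^1(X)_\bR$ be the real span of the pseudo-effective $\bQ$-divisors $G\preceq L$, and let $\cC$ be its intersection with the pseudo-effective cone. The class $L$ lies in the interior of $\cC$ in $N_0(X)$. We may assume $L\not\equiv0$.

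\emph{Step 1. The cone $\cC$ is rational polyhedral.} Consider a birational contraction $\phi:X\dashrightarrow X_1$ to a $\bQ$-factorial Mori fibre space $X_1\rightarrow Z$. Its general fibre is an $\eps$-lc Fano variety by Corollary \ref{image}(1), so it belongs to a fixed bounded family. Hence it contains a general complete intersection curve $C$ with $-K_{X_1}\cdot C\leq N$, where $N$ depends only on $X$. This curve lies in the smooth locus of $X_1$ and moves in a covering family.

The linear form $\ell(G)=\phi_*G\cdot C$ is therefore integral on integral Weil divisors and nonnegative on $\cC$, and $0<\ell(L)\leq N$. The space $N_0(X)$ has a basis of pseudo-effective integral divisors $G\preceq L$. On these, $\ell$ takes bounded integer values. So only finitely many forms $\ell$ on $N_0(X)$ arise in this way.

We claim that they cut out $\cC$. It suffices to find, for a rational class $G\in N_0(X)\setminus\cC$, one with $\ell(G)<0$. After scaling $G$, the class $L+G$ is pseudo-effective, so there are effective $B_i'\to L+G$. By Theorem \ref{birkar} the pairs $(X,(1-c)B_i+cB_i')$ are klt for a fixed $c>0$. Their log canonical classes tend to $cG$. Adding a small general ample divisor for large $i$, we obtain a klt pair $(X,\Gamma)$ such that $K_X+\Gamma$ is not pseudo-effective and $K_X+\Gamma-cG$ is ample. By \cite{BCHM} it has a Mori fibre space. For this one $\ell(K_X+\Gamma)<0$, and hence $\ell(G)<0$.

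\emph{Step 2. The theorem holds if $\dim N_0(X)\geq2$.} In this case $\cC$ is generated by rational classes on its boundary. So we may assume $\ell(R)=0$ for some $X_1\rightarrow Z$ as above. We will construct birational contractions $X_j$ of $X$. We write $R_j$ for the pushforward of $R$, and $p$, $q_j$ for the maps to $X$, $X_j$ from a common resolution.

We have $R_1\equiv_Z0$. The restriction of $p^*R-q_1^*R_1$ to a very general fibre over $Z$ is pseudo-effective and exceptional over the fibre of $X_1$. Hence it is effective, so the horizontal coefficients of $p^*R-q_1^*R_1$ are nonnegative.

Push a klt Calabi--Yau structure forward from $X$ to $X_1$. The divisors contracted by $\phi$ have generalized log discrepancy at most one. Let $X_2\rightarrow X_1$ be a $\bQ$-factorial model extracting exactly those which are vertical over $Z$. It is an isomorphism over the generic point of $Z$, and $X\dashrightarrow X_2$ contracts only horizontal divisors. Therefore $R\geq p_*q_2^*R_2$, and it suffices to prove that $R_2$ is $\bQ$-effective.

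The variety $X_2$ is of Fano type over $Z$. Indeed, $-K_{X_2}$ is big over $Z$, so $-K_{X_2}\sim_{\bQ,Z}A+G$ with $A$ ample and $G\geq0$. If $(B_i'')$ is a Calabi--Yau sequence on $X_2$, then $(1-c)B_i''+cG$ is a klt log Fano boundary over $Z$ for small $c$ and large $i$.

Run an $R_2$-MMP over $Z$. It ends with $X_3$ on which $R_3$ is semiample over $Z$ and defines a fibre space $X_3\rightarrow Z_3$. We have $\dim Z_3=\dim Z$, since $R_2$ is trivial on the general fibre. A $K_{X_3}$-MMP over $Z_3$ then ends with a Mori fibre space $g:X_4\rightarrow Z_4$. Here $R_4\sim_\bQ g^*R'$ for a pseudo-effective divisor $R'$ on $Z_4$, and $\kappa(X_2,R_2)=\kappa(Z_4,R')$. We may assume that $Z_4$ is not a point.

By Corollary \ref{image}, $X_4$ and $Z_4$ are potentially klt. Also $Z_4$ is $\bQ$-factorial and rationally connected, of dimension less than $n$. After scaling $R$, the divisor $-K_{X_4}-g^*R'$ is pseudo-effective. So for $A$ ample on $X_4$ and each rational $t>0$, there is an inclusion
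$$\cO(mR')\subset g_*\cO(m(-K_{X_4}+tA))$$
for some $m$. Proposition \ref{det}, with $t\to0$, gives $R'\preceq-K_{Z_4}$. By induction $R'$ is $\bQ$-effective.

\smallskip
It remains to treat $\dim N_0(X)=1$, that is, to prove that $L$ is $\bQ$-effective. Suppose that it is not. By Proposition \ref{model} we may assume that $L$ is nef. By Step 2 we still have $\dim N_0(X)=1$. Hence
\begin{equation}\label{nodiv}
\text{no nonzero effective divisor $G$ on $X$ satisfies }G\preceq L.
\end{equation}

\emph{Step 3. There is $c>0$ with the following property. If $\pi:W\rightarrow X$ is a resolution, $G\geq0$, and $\pi^*L-G$ is pseudo-effective, then $\ord_EG\leq(1-c)a(E;X)$ for all $E$.}

Write $a(E)=a(E;X)$, and for rational $t\in[0,1]$ put
$$\psi_t(E)=\sigma_E(\pi^*L-tG)+t\ord_EG.$$
This is convex in $t$, and $\psi_0=0$. Also $\psi_1\leq Ca$ for some $C$ depending on $G$, because effective divisors of bounded degree have log canonical thresholds bounded below.

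Suppose that $\inf(a-\psi_t)>0$. We claim that $a-\psi_t\geq1$. If not, Lemma \ref{approx} gives a Calabi--Yau sequence $(B_m)$, a divisor $E$ and $\delta>0$ with $a(E;X,B_m)\leq1-\delta$ for all large $m$. If $E$ lies on $X$, then $E\preceq L$, against \eqref{nodiv}. Otherwise let $\rho:X'\rightarrow X$ be a $\bQ$-factorial model extracting only $E$. The crepant pullbacks of the $B_m$ form a Calabi--Yau sequence on $X'$, and they contain $\delta E$. So $X'$ is potentially klt, $E\preceq-K_{X'}$, and
$$\rho^*L=-K_{X'}+(a(E)-1)E\preceq-K_{X'}.$$
The classes of $E$ and $\rho^*L$ are independent. By Step 2 for $X'$, the divisor $\rho^*L$ is $\bQ$-effective. This contradiction proves the claim.

We can now apply Lemma \ref{approx} with $\eps=1/2$, followed by Theorem \ref{birkar}. This gives $c>0$, depending only on $X$, such that
$$\inf(a-\psi_t)>0\quad\Longrightarrow\quad\psi_t\leq(1-c)a.$$
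Fix a rational $0<\theta<1$ with $\theta C\leq c/2$. If $\psi_t\leq(1-c)a$ and $t'=(1-\theta)t+\theta$, then $\psi_{t'}\leq(1-c/2)a$ by convexity. The implication above improves this to $\psi_{t'}\leq(1-c)a$. Starting from $t=0$, we obtain $t\ord_EG\leq(1-c)a(E)$ for a sequence of $t$ tending to $1$.

\emph{Step 4. The contradiction.} Let $\pi:W\rightarrow X$ be a log resolution and $\varphi$ a psh weight with minimal singularities on $\pi^*L$. On a smooth model containing $E$, the pullback of $L$ minus $\nu_E(\varphi)E$ is pseudo-effective, by Siu's decomposition. So Step 3 and Proposition \ref{lelong} show that $\varphi$ has no positive Lelong numbers. Hence the multiplier ideals of all $m\varphi$ are trivial. For $mL$ Cartier, the hard Lefschetz theorem \cite[Theorem 0.1]{DPS} then gives surjections
$$H^0(W,\Omega_W^{n-q}\otimes\cO(m\pi^*L))\rightarrow H^q(W,K_W+m\pi^*L).$$
The polynomial $\chi(W,K_W+m\pi^*L)$ has constant term $\pm1$, because $W$ is rationally connected. So for some $k$ there are nonzero sections $\omega_m$ of $\Omega_W^k\otimes\cO(m\pi^*L)$ for infinitely many $m$. We have $k>0$, since $L$ is not $\bQ$-effective.

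Let $\cE$ be the saturated subsheaf of reflexive $k$-forms on $X$ generically spanned by the $\omega_m$. Each $\omega_m$ can be completed by others to a generic basis of $\cE$. Taking exterior products gives effective divisors
$$G_j\sim c_1(\cE)+jL$$
for infinitely many $j>0$. Since $X$ is $\bQ$-factorial and klt with $-K_X$ nef, subsheaves of tensor powers of its reflexive cotangent sheaf have nonpositive degree on all movable curve classes (\cite[Theorem 1.4]{Ou}; see \cite[Section 4]{LMPTX}). Thus $-c_1(\cE)$ is pseudo-effective and $G_j\preceq L$. By \eqref{nodiv} all $G_j$ vanish. Two values of $j$ now give $L\sim_\bQ0$, a contradiction.
\end{proof}

\subsection{The general case}

To remove rational connectedness we need invariant sections. The computation of weights at fixed points in the next lemma is in the spirit of \cite{Mu}.

\begin{lemma}\label{torus}
Let $(F,\Delta)$ be a rationally connected projective klt pair with $L=-(K_F+\Delta)$ nef. Suppose that a torus $T$ acts on the pair. Then $H^0(F,mL)^T\neq0$ for some $m>0$, with respect to the natural linearization.
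\end{lemma}
\begin{proof}
We first show that $0$ lies in the convex hull of the finitely many weights of $L$ at the fixed points. If not, some one-parameter subgroup $\lambda$ is negative on all of them. Take an equivariant log resolution with crepant boundary $\sum b_jD_j$, where $b_j<1$. We may assume that $\lambda$ and $T$ have the same fixed points on it. At a point of the source of the Bia{\l}ynicki-Birula decomposition, all weights $w_j$ of $\lambda$ on the tangent space are nonnegative. The weight of $L$ there is $\sum(1-b_j)w_j\geq0$, where $b_j=0$ for directions not normal to a boundary component. This is a contradiction.

Fix a linearized ample divisor $A$. For rational $\delta>0$, each fixed point admits a semi-invariant section of a multiple of $L+\delta A$ which does not vanish there. Multiplying such sections, we find a rational character $\chi_0$, independent of $\delta$, such that some $m(L+\delta A)$ has a nonzero section of weight $m\delta\chi_0$. Also, write $T=\mathbb G_m^k$. The section ring of $L+A$ is finitely generated, so there is $C$ such that the weights $\chi$ of sections of $m(L+\delta A)$ satisfy $|\chi_j|\leq Cm$ for all $0<\delta\leq1$.

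Take an integer $N\geq\max\{C,1\}$ and put $S=(\bP^N\times\bP^N)^k$. Consider the $T$-torsor over $S$ which attaches to a character $\chi$ the line bundle $\cO_S(\chi)=\boxtimes_j\cO(\chi_j,-\chi_j)$. Let $g:(\cF,\Delta_\cF)\rightarrow S$ be the associated bundle with fibre $(F,\Delta)$. It is a rationally connected projective klt pair. A linearized line bundle $M$ on $F$ induces $M_\cF$ on $\cF$, and
$$g_*M_\cF=\bigoplus_\chi H^0(F,M)_\chi\otimes\cO_S(\chi).$$
In particular $H^0(\cF,M_\cF)=H^0(F,M)^T$. Note that $L_\cF=-(K_{\cF/S}+\Delta_\cF)$.

By the bound on the weights, $(L+\delta A)_\cF-g^*K_S$ is nef. Letting $\delta\to0$ shows that $-(K_\cF+\Delta_\cF)$ is nef. The section of weight $m\delta\chi_0$ shows that $(L+\delta A)_\cF-\delta g^*\cO_S(\chi_0)$ is $\bQ$-effective, so $L_\cF$ is pseudo-effective. A small $\bQ$-factorialization of $\cF$ is potentially klt, and on it $L_\cF\preceq-K_\cF$. By Theorem \ref{face}, $L_\cF$ is $\bQ$-effective.
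\end{proof}

\begin{corollary}\label{nonvan}
If $(X,\Delta)$ is potentially klt, then $-(K_X+\Delta)$ is $\bQ$-effective.
\end{corollary}
\begin{proof}
By Proposition \ref{model}, applied to a small $\bQ$-factorialization, we may assume that $-(K_X+\Delta)$ is nef. The assertion is invariant under finite quasi-\'etale covers. After such a cover, the structure theorem \cite[Theorem 1.1]{MW}, in the form obtained in \cite[Section 2]{Mu}, gives a locally constant fibration $(X,\Delta)\rightarrow S$ with the following properties. We have $K_S\sim_\bQ0$. The fibre $(F,\Delta_F)$ is a rationally connected klt pair with $-(K_F+\Delta_F)$ nef. The Zariski closure $\mathsf G$ of the monodromy in $\operatorname{Aut}(F,\Delta_F)$ is a connected commutative linear algebraic group.

Write $\mathsf G=T\times\mathsf U$ with $T$ a torus and $\mathsf U$ unipotent. By Lemma \ref{torus}, some $H^0(F,-m(K_F+\Delta_F))^T$ is nonzero, and $\mathsf U$ fixes a nonzero vector in it. This monodromy invariant section defines a nonzero section of $-m(K_{X/S}+\Delta)$ on $X$.
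\end{proof}

\section{The inequality for the anti-canonical Iitaka dimension}

\begin{theorem}\label{cp}
Let $(Y,D)$ be potentially klt and $H=-(K_Y+D)$. Then $\kappa^+(Y,H)=\kappa(Y,H)$.
\end{theorem}
\begin{proof}
We may assume that $Y$ is $\bQ$-factorial. Let $G\geq0$ with $H-G$ pseudo-effective. Choose effective divisors $B_i'\to H-G$ and a Calabi--Yau sequence $(B_i)$ for $(Y,D)$. By Theorem \ref{birkar}, for a small $c>0$ the divisors $(1-c)B_i+cB_i'$ form a Calabi--Yau sequence for $(Y,D+cG)$. This pair is therefore potentially klt, and $H-cG$ is $\bQ$-effective by Corollary \ref{nonvan}. Hence $\kappa(Y,H)\geq\kappa(Y,G)$.
\end{proof}

\begin{theorem}\label{main}
Let $f:X\rightarrow Y$ be an algebraic fibre space between normal projective varieties, with general fibre $F$. Let $(X,\Delta)$ be a pair, $D$ a $\bQ$-Cartier divisor on $Y$, and $L=-(K_X+\Delta)-f^*D$. Assume one of the following:
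\begin{enumerate}
\item $D=0$ and $(X,\Delta)$ is potentially klt;
\item $(Y,D)$ is a potentially klt pair and {\rm(N)} holds;
\item {\rm(E)} holds.
\end{enumerate}
Then
$$\kappa(X,L)\leq\kappa(F,L|_F)+\kappa(Y,-K_Y-D).$$
\end{theorem}
\begin{proof}
Case (3) is part of Theorem \ref{plus}, and case (2) follows from Theorems \ref{plus} and \ref{cp}.

In case (1), replace $X$ by a small $\bQ$-factorialization. This changes none of the three terms. Condition (N) holds by \eqref{globalN}, so Theorem \ref{plus} applies. By Corollary \ref{image}(2), $Y$ has a potentially klt small $\bQ$-factorialization. Theorem \ref{cp} then gives $\kappa^+(Y,-K_Y)=\kappa(Y,-K_Y)$.
\end{proof}

\begin{remark}
For $\bQ$-Gorenstein $Y$, case (3) is the inequality of \cite[Theorem 3.1]{BBC}, which includes \cite[Theorem 4.1]{Ch}. Case (2) answers Question \ref{q} positively whenever the base is potentially klt. In all three cases the proof gives slightly more: $\kappa(F,L|_F)$ may be replaced by the dimension of the image of $F$ under the Iitaka map of $L$.
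\end{remark}

\section{Counterexamples and a further question}

We write $\bP(\cE)$ for the bundle of rank one quotients of $\cE$, and omit some pullbacks from the notation. The first example shows why nonvanishing cannot be avoided.

\begin{example}\label{ex1}
Let $Y$ be smooth and projective with $-K_Y$ pseudo-effective. Let $X=\bP_Y(\cO\oplus\cO(-K_Y))$, with projection $f$ and tautological divisor $\xi$. Then $-K_X\sim2\xi$ is effective, and $\mathbf B_-(-K_X)\subset f^{-1}\mathbf B_-(-K_Y)$. For this $f$, inequality \eqref{ineq} implies $\kappa(Y,-K_Y)\geq0$. If $-K_Y$ is nef, then so is $-K_X$.

Now let $C$ be a curve of genus two, $P$ a non-torsion divisor of degree zero on it, and $Y=\bP_C(\cO\oplus\cO(K_C+P))$. Then $-K_Y$ is numerically twice the negative section, while
$$H^0(Y,-mK_Y)=\bigoplus_{j=0}^{2m}H^0\big(C,(j-2m)K_C+(j-m)P\big)=0$$
for all $m>0$. So Question \ref{q} has a negative answer for a smooth threefold.
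\end{example}

The failure is not caused only by a term being $-\infty$.

\begin{example}\label{ex2}
Let $S=E_1\times E_2$ be a product of elliptic curves. Let $P$ be the pullback of a non-torsion divisor of degree zero on $E_1$, and $A$ the pullback of a point of $E_2$. Put $Y=\bP_S(\cO\oplus\cO(P+A))$. Its tautological divisor $\zeta$ is nef, there is a section $S_0\sim\zeta-P-A$, and $-K_Y\sim\zeta+S_0$. We have
$$H^0(Y,-mK_Y)=\bigoplus_{j=-m}^mH^0(S,j(P+A))=\bC,$$
so $\kappa(Y,-K_Y)=0$.

Let $f:X=\bP_Y(\cO(\zeta-P)\oplus\cO(P))\rightarrow Y$. Its tautological divisor $\xi$ is nef, and $-K_X\sim2\xi+f^*S_0$. Moreover
$$H^0(X,m\xi)=\bigoplus_{\substack{a+b=m\\a,b\geq0}}\ \bigoplus_{j=0}^aH^0\big(S,(j+b-a)P+jA\big).$$
A summand is nonzero exactly when $j=a-b\geq0$, and it then has dimension $\max\{j,1\}$. So $h^0(X,m\xi)$ grows like $m^2$, and $\kappa(X,\xi)=2$. In the same way, $H^0(X,-mK_X)$ is the sum of the spaces $H^0(S,(a-b)A)$ over $a+b=2m$ with $a\geq b\geq0$. Hence
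$$\kappa(X,-K_X)=2>1+0=\kappa(F,-K_F)+\kappa(Y,-K_Y),$$
although $\mathbf B_-(-K_X)\subset f^{-1}(S_0)$ is vertical.

Finally take $\Delta=f^*S_0$, a smooth vertical divisor. The pair $(X,\Delta)$ is log canonical, and $-(K_X+\Delta)\sim2\xi$ is nef of Iitaka dimension two. So Theorem \ref{intromain} does not extend to log canonical pairs.
\end{example}

\begin{example}
An arbitrary twist $D$ cannot be allowed in the nef case. Let $Y$ be an elliptic curve, $P$ a non-torsion divisor of degree zero, $X=\bP_Y(\cO\oplus\cO(P))$ and $D=-P$. Then $L=-K_X-f^*D$ is twice the tautological divisor, so it is nef and effective. But $\kappa(Y,-K_Y-D)=-\infty$.
\end{example}

All three examples exploit the difference between numerical and linear equivalence. We have not settled the fully numerical statement, in which $\kappa_\sigma$ is Nakayama's numerical dimension.

\begin{question}
Does {\rm(N)} imply $\kappa_\sigma(X,L)\leq\kappa_\sigma(F,L|_F)+\kappa_\sigma(Y,-K_Y-D)$ for $\bQ$-Gorenstein $Y$ and very general $F$?
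\end{question}

\end{document}
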